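\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\hyp}{{}_2F_1}
\newcommand{\voa}{vertex operator algebra}
\newcommand{\VOA}{Vertex Operator Algebra}
\newcommand{\strat}{strongly rational}

\begin{document}

\title[The Minimal Weight of Iterated Orbifolds]{Triality and the Minimal Weight of Iterated Orbifolds of Lattice Vertex Operator Algebras}
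\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a unitary \voa{} of central charge $c\geq180$ with a non-trivial primary vector of weight at most $4$ has such a vector fixed by any given finite group of unitary automorphisms, with two possible exceptions. These correspond to the diagram automorphism of $A_2$ and to the triality of $D_4$.

We then show that for $c\geq1000$ the exceptions cannot be reached from a lattice. Hence every \voa{} of such a central charge that is obtained from a lattice \voa{} by any number of orbifold constructions, with arbitrary finite groups, has minimal weight at most $4$. In particular, the method that produces the Moonshine module and Schellekens' list yields holomorphic \voa{}s of bounded minimal weight only, and extremal ones in only finitely many central charges.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
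\tableofcontents

\section{Introduction}
The Leech lattice is the first of many even, unimodular lattices without short vectors. By a theorem of Conway and Thompson the minimal norm of such lattices can grow linearly with the rank (see \cite{MH73}).

The corresponding invariant of a \voa{} $V$ is its \emph{minimal weight} $\mu(V)$, the smallest positive weight of a non-zero Virasoro primary vector. Höhn showed that a \strat{}, holomorphic \voa{} of central charge $c>0$ satisfies
\begin{equation*}
\mu(V)\leq\lfloor c/24\rfloor+1,
\end{equation*}
and he called $V$ \emph{extremal} if equality holds \cite{Hoe95}. The Moonshine module $V^\natural$ \cite{FLM88} is extremal. Witten proposed extremal \voa{}s of central charge $24k$ as duals of three-dimensional gravity, with large $k$ as the semiclassical limit \cite{Wit07}. It is natural to ask whether one can at least construct holomorphic \voa{}s of arbitrarily large minimal weight.

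The main tool available is the orbifold construction \cite{FLM88,DGM96,EMS20}, which replaces $V$ by an extension of the fixed-point subalgebra $V^G$ under a finite group $G$. In central charge $24$ it produces all known examples. Möller and Scheithauer proved that each \strat{}, holomorphic \voa{} with $c=24$ and $V_1\neq\{0\}$ is, like $V^\natural$, a cyclic orbifold of the Leech lattice \voa{} \cite{MS23}. In central charges $48$ and $72$ Gemünden and Keller used orbifolds to search for examples with few states of small weight \cite{GK19,GK21}.

A single orbifold of a lattice \voa{} by lifted lattice automorphisms has minimal weight at most $4$, because the orthogonal group fixes a primary vector of weight $4$ in the Heisenberg \voa{}. However, the orbifold may have new automorphisms which move this vector, and then the construction can be repeated. This does happen: the Monster fixes no non-trivial primary vector of weight less than $12$ in $V^\natural$ (see \cite{Hoe08}). There is no classification of the groups that appear in the course of such an iteration.

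Our main result is that in large central charge the iteration never gets past weight~$4$.
\begin{thm*}[\autoref{thm:main}]
Let $V^{(0)}$ be a \strat{}, unitary \voa{} of central charge $c\geq1000$ with $\mu(V^{(0)})\leq2$. Let $V^{(1)},\ldots,V^{(m)}$ be simple \voa{}s of CFT-type such that each $V^{(i+1)}$ is a conformal extension of the fixed-point subalgebra of $V^{(i)}$ under a finite group. Then $\mu(V^{(m)})\leq4$.
\end{thm*}
The groups and the number of steps are arbitrary. The assumption $\mu(V^{(0)})\leq2$ holds for lattice \voa{}s, and also for every extension of a non-trivial tensor product.
\begin{thm*}[\autoref{cor:main}]
The minimal weights of the holomorphic \voa{}s obtained from lattice \voa{}s by iterating orbifold constructions and tensor products are bounded. None of these \voa{}s is extremal of central charge $c\geq1000$.
\end{thm*}

We do not study the groups at all. Instead we use the positivity of four-point functions to find vectors which every group has to fix.
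\begin{thm*}[\autoref{thm:inv}]
Let $V$ be a unitary \voa{} of central charge $c\geq180$ with $\mu(V)\leq4$ and $G$ a finite group of unitary automorphisms of $V$. Then $\mu(V^G)\leq4$, unless $V$ contains a Zamolodchikov vector or a triality pair.
\end{thm*}
A Zamolodchikov vector is a generator of the $\mathcal{W}_3$-algebra \cite{Zam85}. A triality pair consists of two primary vectors of weight $4$ whose operator products are modelled on those in the $\mathcal{W}$-algebra of type $D_4$. It appears because two inequalities for the same structure constant, an upper and a lower bound, meet exactly for every value of $c$.

Most of the remaining work goes into excluding triality pairs. The difficulty is that one of the two vectors may come from a twisted module, so that it is invisible one step earlier. We show that this vector always generates a simple current. This allows us to trace the pair back through all the preceding steps.

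The averages that we use for $\mu(V)\leq3$ are variants of the Casimir vectors of Matsuo \cite{Mat01}, which also underlie Höhn's conformal designs \cite{Hoe08}. The use of critical points of a cubic form goes back, for the Griess algebra, to Meyer and Neutsch \cite{MN93}. Crossing relations for $\mathcal{W}$-algebras were studied in \cite{Zam85,Bou88}. That $\mathcal{W}$-algebras of type $A$ and large central charge have no non-vacuum unitary modules of small weight was shown in \cite{ACHMP18}, and \autoref{prop:light}~(1) is the simplest case of this.

We remark that our results concern constructions and do not decide whether extremal \voa{}s exist. Lin and Pei exclude them for infinitely many central charges, assuming a conjecture of Segal, Stolz and Teichner \cite{LP23}. We also say nothing about subalgebras of finite index that do not come from groups, or about the uniqueness of $V^\natural$. The constant $1000$ has not been optimised.

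\subsection*{Outline}
In \autoref{sec:voa} we collect the results on unitary \voa{}s, fixed-point subalgebras and simple currents that we need.

In \autoref{sec:four} we derive sum rules for four-point functions and prove a sharp inequality for primary vectors of weight $4$.

In \autoref{sec:inv} we construct invariant primary vectors.

In \autoref{sec:exc} we study the two exceptions and show that they are inherited by subalgebras and extensions.

In \autoref{sec:main} we bound the minimal weight of iterated orbifolds.

\subsection*{Notation}
All \voa{}s are complex, simple and of CFT-type. Subalgebras and extensions have the same conformal vector $\omega$. For $a$ of weight $n$ we write $Y(a,z)=\sum_ra_rz^{-r-n}$ and $o(a)=a_0$. We denote by $\Vir$ the subalgebra generated by $\omega$ and by $\Vir\cdot v$ the Virasoro module generated by $v$.


\section{\VOA{}s}\label{sec:voa}
In this section we fix our conventions on unitarity and state the general results on which the paper relies.

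\subsection{Unitary \VOA{}s}
A unitary \voa{} $V$ carries a positive-definite Hermitian form $(\cdot,\cdot)$ which is invariant with respect to an antilinear involution $\theta$ \cite{DL14,CKLW18}. Lattice \voa{}s are unitary, and so are tensor products of unitary \voa{}s. A subalgebra $U$ is \emph{unitary} if it is stable under $\theta$. The orthogonal projection onto $U$ is then a homomorphism of $U$-modules.

Let $\Pi_h=\Pi_h(V)$ be the space of primary vectors of weight $h$. Since $V$ is a completely reducible Virasoro module, $V_h=\Vir_h$ for $h<\mu(V)$. A quasi-primary vector $a$ is \emph{Hermitian} if $a_r^*=a_{-r}$ for all $r$. The Hermitian vectors form a real form $\Pi_h^\R$ of $\Pi_h$. We call a non-zero primary vector \emph{light} if its weight is $1$, $2$, $3$ or $4$.

For primary vectors $a,b$ we denote by $[ab]_H$ the projection to $\Pi_H$ of the coefficient of weight $H$ in $Y(a,z)b$. These vectors determine $Y(a,z)b$ by conformal symmetry. We need the first terms explicitly. Define
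\begin{equation*}
\chi_H:=L_{-2}-\frac{3}{4H+2}L_{-1}^2,\quad N_H:=\frac{c}{2}+\frac{H(8H-5)}{2H+1},\quad e_H(d):=d+\frac{H(H-1)}{4H+2}.
\end{equation*}
If $u\in\Pi_H$, then $\chi_Hu$ is quasi-primary of squared norm $N_H\|u\|^2$.

\begin{lem}\label{lem:desc}
Let $c>1$, let $a,b$ be primary of the same weight $d$ and $u=[ab]_H$ with $H>0$. The quasi-primary descendants of $u$ that occur in the coefficients of $Y(a,z)b$ of weights $H+2$ and $H+3$ are $(e_H(d)/N_H)\chi_Hu$ and $0$, respectively. Moreover, $(v,o(\chi_Hu)v)=e_H(h)(v,o(u)v)$ for every primary vector $v$ of weight $h$ in a unitary module.
\end{lem}
\begin{proof}
Let $u_m$ be the component in $\Vir\cdot\Pi_H$ of the coefficient of weight $H+m$. Then $L_ku_m=(H+m-k+(k-1)d)u_{m-k}$ for $k>0$. This gives $(\chi_Hu,u_2)=e_H(d)\|u\|^2$. The quasi-primary descendant of level $3$ is
\begin{equation*}
\Big(L_{-3}-\frac{2}{H+2}L_{-1}L_{-2}+\frac{1}{(H+1)(H+2)}L_{-1}^3\Big)u,
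\end{equation*}
and its scalar product with $u_3$ is $((H+2d)-2(H+d)+H)\|u\|^2=0$. Finally, the expectation values of $o(L_{-2}u)$ and $o(L_{-1}^2u)$ in $v$ are $h+H$ and $H(H+1)$ times that of $o(u)$.
\end{proof}

\subsection{Fixed Points and Extensions}
The following statements ensure that the iteration stays within the class of \strat{}, unitary \voa{}s.
\begin{prop}\label{prop:known}
Let $V$ be \strat{} and unitary.
\begin{enumerate}
\item Every finite subgroup of $\Aut(V)$ is conjugate to a group $G$ of unitary automorphisms, and $V^G$ is a \strat{}, unitary subalgebra.
\item Every irreducible $V$-module has a positive-definite, invariant Hermitian form.
\item Every extension of $V$ is \strat{} and has a unitary structure extending that of $V$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $V$ is finitely generated, $\Aut(V)$ is a linear algebraic group acting faithfully on a finite sum of weight spaces. It is closed under adjoints because $g^*=\theta g^{-1}\theta$. Hence its unitary elements form a maximal compact subgroup, into which every finite subgroup can be conjugated. The strong rationality of $V^G$ is proved in \cite{CM16} for solvable $G$ and in \cite{Rie26}, Section~7.2, based on \cite{McR21}, for all finite $G$.

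By \cite{OAI26} the irreducible $V$-modules are unitarisable and the canonical forms on their fusion products are positive, i.e.\ $V$ is completely unitary. This contains (2), and (3) then follows from \cite{HKL15,CGGH23}.
\end{proof}
Note that (2) implies that every irreducible module other than $V$ has positive conformal weight.

\subsection{Simple Currents}
We shall have to compare an extension of index $2$ with an arbitrary second extension.
\begin{prop}\label{prop:current}
Let $U$ be \strat{} and unitary, and let $\tilde{U}=U\oplus J$, $J\neq\{0\}$, be a $\Z_2$-graded, unitary extension with grading involution $\sigma$. Let $V$ be any unitary extension of $U$. Then $V$ has a unitary automorphism $g$ with $g^2=1$, trivial on $U$, whose eigenspaces $V^\pm$ have the following properties.
\begin{enumerate}
\item Either $\tilde{U}$ embeds over $U$ into $V$ as a unitary subalgebra, or there is a $\Z_2$-graded, unitary \voa{} $V^+\oplus J'$ containing $\tilde{U}$ as a graded, unitary subalgebra.
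\item The $U$-module $V^-$ is contained in a unitary, $\sigma$-twisted $\tilde{U}$-module with weights in $\frac{1}{2}\Z_{>0}$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the description of extensions and their twisted modules by commutative algebras in the category of $U$-modules \cite{HKL15,McR21}. Since $U=\tilde{U}^\sigma$, the module $J$ is a simple current of order $2$ \cite{CM16}. Its monodromy with an irreducible $U$-module is a sign, and this sign is multiplicative under fusion. We let $g$ act on the irreducible summands of $V$ by these signs.

Then $V^+$ has trivial monodromy with $\tilde{U}$, so that $V^+\boxtimes_U\tilde{U}=V^+\oplus J'$ is a commutative algebra with trivial twist. If $J$ does not occur in $V^+$, this algebra contains $U$ exactly once and is a simple, $\Z_2$-graded \voa{} of CFT-type. It is unitary by \autoref{prop:known}. If $J$ occurs in $V^+$, then $U\oplus J$ is a subalgebra of $V$, isomorphic to $\tilde{U}$ by the uniqueness of simple-current extensions. In both cases the self-dual module $J$ has multiplicity $1$ and is therefore stable under $\theta$. The restriction of $\theta$ to $J$ is determined up to a sign by its restriction to $U$, and positivity fixes the sign. So the induced unitary structure on $\tilde{U}$ is the given one. This proves (1).

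Let $M$ be an irreducible $U$-submodule of $V^-$. Then $N=M\oplus(J\boxtimes M)$ is an irreducible $\sigma$-twisted $\tilde{U}$-module, and the second summand has weights in $\frac{1}{2}+\Z$. All weights are positive because neither summand is isomorphic to $U$. The complex conjugate of the contragredient module of $N$ also contains $M$ and hence is isomorphic to $N$. Thus $N$ has a non-degenerate, invariant Hermitian form extending that of $M$. It is definite on $J\boxtimes M$ by \autoref{prop:known}. To find the sign, take non-zero vectors $v\in M$ and $b\in J$, with $b$ Hermitian and quasi-primary. For large $r$ the number $(b_{-r}v,b_{-r}v)=(v,[b_r,b_{-r}]v)$ is a polynomial in $r$ whose leading coefficient is a positive multiple of $\|b\|^2\|v\|^2$. So the form is positive, and (2) follows by summing over $M$.
\end{proof}


\section{Four-Point Functions}\label{sec:four}
In this section we compare two expansions of a four-point function. One involves the operator product of a field with itself, the other has non-negative coefficients.

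\subsection{Sum Rules}
Let $V$ be unitary and $a\in\Pi_n^\R$, $n>0$, a unit vector. Let $v$ be a homogeneous unit vector in a unitary $V$-module. We allow the module to be twisted by an involution of which $a$ is an eigenvector, so that the modes $a_r$ are indexed by $\Z$ or by $\frac{1}{2}+\Z$. Then
\begin{equation*}
\Phi(z):=z^n(v,Y(a,1)Y(a,z)v)=\sum_r\|a_{-r}v\|^2z^r
\end{equation*}
is a rational function or $z^{1/2}$ times a rational function, respectively, with singularities only at $0$, $1$ and $\infty$.

Let $q_j$ be the quasi-primary part of the coefficient of weight $j$ in $Y(a,z)a$. Then $q_0=\vac$, and $q_j=0$ for odd $j$ by skew-symmetry. We set $c_j:=(v,o(q_j)v)$ and $y:=(1-z)^2/z$. Summing the $L_{-1}$-descendants in the operator product gives the usual expansion at $z=1$,
\begin{align}
y^n\Phi(z)&=\sum_jc_j(1-z)^j\hyp(j,j;2j;1-z)\nonumber\\
&=\sum_jc_j\,y^{j/2}\hyp\big(\tfrac{j}{2},\tfrac{j}{2};j+\tfrac{1}{2};-\tfrac{y}{4}\big)=:\sum_{m\geq0}f_my^m.\label{eq:tchannel}
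\end{align}
In particular,
\begin{equation}\label{eq:fc}
f_0=1,\quad f_1=c_2,\quad f_2=c_4-\tfrac{1}{10}c_2,\quad f_3=c_6-\tfrac{2}{9}c_4+\tfrac{1}{70}c_2.
\end{equation}
The commutator $P(r):=(v,[a_r,a_{-r}]v)$ equals $-\operatorname{Res}_{z=1}\Phi(z)z^{-r-1}$. Since $y^{-m}=\sum_{r>0}\binom{r+m-1}{2m-1}z^r$, we obtain
\begin{equation}\label{eq:comm}
P(r)=\|a_{-r}v\|^2-\|a_rv\|^2=\sum_{m=1}^nf_{n-m}\binom{r+m-1}{2m-1}.
\end{equation}
The residue is a polynomial in $r$, so that this also holds for half-integral $r$.

From now on let $v$ be primary of weight $h>0$. The quasi-primary vector $\Lambda=(L_{-2}^2-\frac{3}{5}L_{-4})\vac$ has squared norm $c(5c+22)/10$, and $o(\Lambda)v=h(h+\frac{1}{5})v$. Hence, if $q_2$ and $q_4$ are replaced by their projections to $\Vir$, then $c_2$, $c_4$ and $f_2$ become
\begin{equation}\label{eq:vir}
\frac{2nh}{c},\qquad\frac{2nh(5n+1)(5h+1)}{5c(5c+22)}\qquad\text{and}\qquad-\alpha(n,h)
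\end{equation}
where
\begin{equation*}
\alpha(n,h):=\frac{nh}{5c}\left(1-\frac{2(5n+1)(5h+1)}{5c+22}\right).
\end{equation*}
Note that $\alpha(n,h)>0$ if $n,h\leq4$ and $c>172$. It is this sign that drives the argument.

We call $v$ a \emph{ground state} for $a$ if $a_rv=0$ for all $r>0$. In this case let $s_r\geq0$ be the squared norm of the quasi-primary part of $a_{-r}v$. Summing the $L_{-1}$-descendants at $z=0$ gives
\begin{equation}\label{eq:schannel}
\Phi(z)=\sum_{r\geq0}s_rz^r\hyp(n+r,n+r;2h+2r;z),
\end{equation}
and for $r>0$ the coefficient of $z^r$ is $P(r)$.

\subsection{Fields of Weight 4}
Let $n=4$. Then \eqref{eq:comm} reads
\begin{equation*}
f_3=P(1),\quad f_2=P(2)-2P(1),\quad f_1=P(3)-4P(2)+5P(1).
\end{equation*}
If the modes of $a$ are integral and $v$ is a ground state, then inserting \eqref{eq:schannel} yields
\begin{equation}\label{eq:f23}
f_3=s_1+\frac{8}{h}s_0,\qquad f_2=s_2+\frac{21-4h}{2h+2}s_1+\frac{84-32h}{h(2h+1)}s_0.
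\end{equation}
For $h=3$ and $h=4$ we also need $f_1$. We find
\begin{align}
h=3:&&f_2&=s_2+\tfrac{9}{8}s_1-\tfrac{4}{7}s_0,&f_1&=s_3-\tfrac{2}{5}s_2-\tfrac{5}{4}s_1+\tfrac{10}{7}s_0,\label{eq:h3}\\
h=4:&&f_2&=s_2+\tfrac{1}{2}s_1-\tfrac{11}{9}s_0,&f_1&=s_3-s_2-\tfrac{10}{11}s_1+\tfrac{20}{9}s_0.\label{eq:h4}
\end{align}

We write $a\cdot b:=[ab]_4$ for $a,b\in\Pi_4$ and $a^2:=a\cdot a$. The trilinear form $(a\cdot b,d)$ on $\Pi_4^\R$ is real and totally symmetric. If $[aa]_2=0$, then \eqref{eq:vir} shows that
\begin{equation}\label{eq:t}
f_1=\frac{8h}{c},\qquad f_2=t-\alpha(4,h)\qquad\text{with}\qquad t:=(v,o(a^2)v).
\end{equation}
We define $C>0$ by
\begin{equation*}
C^2:=\frac{72(c+24)}{c(5c+22)}.
\end{equation*}

\begin{prop}[Triality Inequality]\label{prop:ineq}
Let $V$ be unitary with $c>172$. Let $a\in\Pi_4^\R$ be a unit vector with $[aa]_2=0$ and $v\in\Pi_4$ a unit vector which is a ground state for $a$. Then $t=(v,o(a^2)v)$ and $x:=\|a_0v\|^2$ satisfy
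\begin{equation*}
t\geq-C^2\qquad\text{and}\qquad t+x\geq0.
\end{equation*}
If equality holds in one of these, then $t=-C^2$, $x=C^2$ and $[av]_5=[av]_6=[av]_7=0$.
\end{prop}
\begin{proof}
Let $p_r:=\|[av]_{4+r}\|^2$. By \autoref{lem:desc},
\begin{equation*}
s_0=x,\quad s_1=p_1,\quad s_2=p_2+\frac{392}{9(c+24)}x,\quad s_3=p_3+\frac{5832}{11(11c+350)}p_1.
\end{equation*}
Hence \eqref{eq:h4} and \eqref{eq:t} give
\begin{equation*}
t-\alpha(4,4)=p_2+\tfrac{1}{2}p_1-\kappa x,\qquad\frac{32}{c}=p_3-p_2-\rho p_1+(\kappa+1)x
\end{equation*}
with
\begin{equation*}
\kappa=\frac{11c-128}{9(c+24)}\in\big(1,\tfrac{11}{9}\big),\qquad\rho=\frac{10c-212}{11c+350}\in\big(\tfrac{1}{2},\tfrac{10}{11}\big).
\end{equation*}
Now both constant terms are multiples of $C^2$, namely
\begin{equation*}
\alpha(4,4)=\frac{16(c-172)}{c(5c+22)}=(\kappa-1)C^2,\qquad\frac{32}{c}=(\kappa+1)C^2.
\end{equation*}
In terms of $X:=x-C^2$ and $T:=t+C^2$ the equations are therefore homogeneous:
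\begin{equation*}
T+\kappa X=p_2+\tfrac{1}{2}p_1,\qquad-(\kappa+1)X=p_3-p_2-\rho p_1.
\end{equation*}
Eliminating $p_1$ we get
\begin{equation*}
2\rho T-\delta X=p_3+(2\rho-1)p_2\qquad\text{with}\qquad\delta=1-(2\rho-1)\kappa>0.
\end{equation*}
If $X>0$, then the last equation shows $T>0$. If $X<0$, then the first shows $T\geq\kappa|X|>|X|$. If $X=0$, then $T\geq0$. So $T\geq0$ and $T+X\geq0$, and equality in either forces $X=T=0$ and then $p_1=p_2=p_3=0$.
\end{proof}


\section{Invariant Primary Vectors}\label{sec:inv}
In this section we show that a group of automorphisms can remove all light primary vectors only in two rigid situations.

\begin{defi}
Let $V$ be a unitary \voa{}.
\begin{enumerate}
\item A \emph{Zamolodchikov vector} is a unit vector $a\in\Pi_3^\R$ such that $[aa]_H=0$ for $1\leq H\leq5$.
\item A \emph{triality pair} is a pair $(W,b)$ of orthonormal vectors in $\Pi_4^\R$ such that
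\begin{equation*}
W^2=-b^2=CW,\qquad W\cdot b=-Cb,\qquad[WW]_6=[bb]_6
\end{equation*}
and all other vectors $[WW]_H$, $[Wb]_H$, $[bb]_H$ with $1\leq H\leq7$ vanish.
\end{enumerate}
\end{defi}
In the plane $\R W+\R b$ spanned by a triality pair we have
\begin{equation}\label{eq:square}
(W\cos\varphi+b\sin\varphi)^2=C(W\cos2\varphi-b\sin2\varphi).
\end{equation}
So the relations are invariant under the symmetry group of a triangle. There are three unit vectors $a$ in the plane with $a^2=Ca$, and each forms a triality pair with a unit vector perpendicular to it. The model for the definition is the $\mathcal{W}$-algebra of type $D_4$, where $b$ is the Pfaffian, but we shall not use this.

\begin{thm}[Invariant Primary Vectors]\label{thm:inv}
Let $V$ be a unitary \voa{} of central charge $c\geq180$ with $\mu(V)\leq4$ and $G$ a finite group of unitary automorphisms of $V$. Then $\mu(V^G)\leq4$, or $V$ contains a Zamolodchikov vector or a triality pair.
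\end{thm}
\begin{proof}
Let $n=\mu(V)$ and suppose that $V^G$ has no light primary vector, i.e.\ that it agrees with $\Vir$ up to weight $4$.

First let $n\leq3$. Fix a unit vector $v\in\Pi_n^\R$ and let $a=gv$ for $g\in G$. The averages over $G$ of $q_2$ and $q_4$ lie in $\Vir$. By \eqref{eq:vir} the average of $f_2$ is therefore $-\alpha(n,n)<0$. The rational function $\Phi$ is invariant under $z\mapsto1/z$ by \eqref{eq:tchannel}, so that it is the Laurent polynomial $\sum_{m=0}^{2n}f_my^{m-n}$. Comparing coefficients at $z=0$ gives
\begin{equation*}
f_2=(a,v)^2\quad\text{if }n=1,\qquad f_2=\|a_0v\|^2+2(a,v)^2\quad\text{if }n=2,
\end{equation*}
where we used $a_1v\in V_1=\{0\}$ in the second case. Both expressions are non-negative, a contradiction.

If $n=3$, then $f_2=\|a_{-1}v\|^2-\|a_1v\|^2$ by \eqref{eq:comm}, and $a_1v\in\C\omega$. Let $c_2'$ and $c_4'$ be the first two values in \eqref{eq:vir}. Then $\|a_1v\|^2=(a,v)^2c_2'$, and the component of $a_{-1}v$ in $\Vir$ has squared norm $(a,v)^2(c_4'+\frac{9}{10}c_2')$. Hence
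\begin{equation*}
f_2=-\alpha(3,3)(a,v)^2+\|(a_{-1}v)^\perp\|^2\geq-\alpha(3,3)
\end{equation*}
where $\perp$ denotes the component orthogonal to $\Vir$. Equality holds on average and hence for $g=1$. So $v_{-1}v\in\Vir$, and $v$ is a Zamolodchikov vector by skew-symmetry.

Now let $n=4$. Choose a unit vector $W\in\Pi_4^\R$ at which the cubic form $(W^2,W)$ takes its maximal value $M$. Then $W^2=MW$. A real symmetric trilinear form attains its norm on the diagonal \cite{Ban38}, so that
\begin{equation}\label{eq:banach}
\|a\cdot b\|\leq M\|a\|\|b\|\qquad\text{for all }a,b\in\Pi_4^\R.
\end{equation}

We claim that $M>0$. For $a=v=W$ the expansion at $z=0$ has the same coefficients $c_j=\|q_j\|^2$ as the one at $z=1$, i.e.\ $\Phi(z)=\sum_jc_jz^{j-4}\hyp(j,j;2j;z)$. This gives $P(1)=2c_4-\frac{1}{5}c_2$ and $P(2)=c_6+\frac{25}{9}c_4-\frac{2}{7}c_2$. Then $c_4-\frac{1}{10}c_2=P(2)-2P(1)$ becomes
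\begin{equation*}
\tfrac{20}{9}c_4=c_6+\tfrac{3}{14}c_2,\qquad\text{whence}\qquad c_4/c_2\geq\tfrac{27}{280}.
\end{equation*}
If $M=0$, then $c_4/c_2=441/(5(5c+22))$ by \eqref{eq:vir}, which is smaller than this for $c\geq180$. The claim follows.

The linear form on $\Pi_4^\R$ that maps $a$ to the trace of multiplication by $a$ is $G$-invariant and hence zero. Since $M>0$, there is a unit vector $b\in\Pi_4^\R$ orthogonal to $W$ with $W\cdot b=\lambda b$ and $\lambda<0$. By \eqref{eq:banach}, $\lambda\geq-M$. Orthogonal vectors in $\Pi_4^\R$ are ground states for each other because $V$ agrees with $\Vir$ below weight $4$. So \autoref{prop:ineq} applies to $a=W$ and $v=b$, with
\begin{equation*}
t+x=M\lambda+\lambda^2\leq0.
\end{equation*}
We are in the case of equality. Therefore $\lambda=-C$, $M=C$ and $[Wb]_H=0$ for $H=5,6,7$. Since $(b^2,W)=-C$ and $\|b^2\|\leq C$, also $b^2=-CW$.

Finally, apply \autoref{prop:ineq} to $a=(W+b)/\sqrt{2}$ and $v=(W-b)/\sqrt{2}$. Here $a^2=-v^2=-Cb$, so that $t=-C^2$. Hence $[WW]_6-[bb]_6=2[av]_6=0$, and $(W,b)$ is a triality pair.
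\end{proof}


\section{Exceptional \VOA{}s}\label{sec:exc}
In this section we show that a Zamolodchikov vector or a triality pair leaves no room for further light primary vectors, even in twisted modules. We deduce that the exceptions can be followed through subalgebras and extensions. Throughout, $c\geq1000$.

\subsection{Partners}
Let $(W,b)$ be a triality pair in a unitary \voa{} $V$ and $\langle W\rangle$ the subalgebra generated by $\omega$ and $W$. We call $b'\in\Pi_4$ a \emph{partner} of $W$ if
\begin{equation*}
W_rb'=0\text{ for }r>0,\qquad W_0b'=-Cb',\qquad W_{-r}b'\in\Vir\cdot b'\text{ for }r=1,2,3.
\end{equation*}
The partners form a vector space containing $b$.

\begin{prop}\label{prop:partner}
Every partner of $W$ is a multiple of $b$, and all coefficients of $Y(b,z)b$ lie in $\langle W\rangle$.
\end{prop}
\begin{proof}
We treat the two claims together. Either let $b'\neq0$ be a partner orthogonal to $b$ and $A=\{0\}$, or let $b'=b$ and $A=\langle W\rangle$. It suffices to show that all coefficients of $Y(b,z)b'$ lie in $A$, since in the first case this contradicts the simplicity of $V$.

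Otherwise, let $j$ be the smallest weight of a coefficient that is not in $A$, and let $u\neq0$ be its projection to $A^\perp$. In both cases $j>0$. The span of the coefficients of $Y(b,z)b'$ is stable under $L_k$ for $k\geq0$. Hence the Virasoro module that they generate is contained in $A$ in weights less than $j$. This module contains the coefficients of $Y(d,z)b'$ for all $d\in\Vir\cdot b$ and so, by the commutator formula, those of $W_2Y(b,z)b'$. The projection to $A^\perp$ commutes with the modes of $\omega$ and $W$. It follows that $u$ is primary and $W_2u=0$. Thus
\begin{equation}\label{eq:ward}
0=(u,W_{-2}Y(b,z)b')=(u,Y(zW_{-3}b+W_{-2}b,z)b')+(u,Y(b,z)W_{-2}b').
\end{equation}
By \autoref{lem:desc}, with $\gamma=e_4(4)/N_4=28/(3(c+24))$,
\begin{equation*}
W_{-2}b=-C\big(\tfrac{5}{36}L_{-1}^2+\gamma\chi_4\big)b,\qquad W_{-3}b=-C\big(\tfrac{1}{36}L_{-1}^3+\tfrac{\gamma}{2}L_{-1}\chi_4\big)b,
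\end{equation*}
and the same holds for $b'$. Scale $u$ so that $(u,Y(b,z)b')=z^p$ where $p=j-8$. Applying $L_{-1}^2$ to either of $b$, $b'$ multiplies this function by $p(p-1)z^{-2}$, and applying $L_{-2}$ multiplies it by $(4-p)z^{-2}$. So $\chi_4$ multiplies it by $ez^{-2}$ with $e=-(p+8)(p-3)/6$. Now \eqref{eq:ward} becomes
\begin{align*}
0&=\tfrac{1}{36}p(p-1)(p-2)+\tfrac{\gamma}{2}(p-2)e+2\big(\tfrac{5}{36}p(p-1)+\gamma e\big)\\
&=\frac{j\big((c-4)p(p-1)+168\big)}{36(c+24)}.
\end{align*}
The last expression is positive because $j>0$ and $p\in\Z$, a contradiction.
\end{proof}

\begin{cor}\label{cor:graded}
Let $U$ be a unitary subalgebra of $V$ with $W\in U$ and $b\notin U$, and let $J$ be the $U$-module generated by $b$. Then $U\oplus J$ is a $\Z_2$-graded, unitary subalgebra of $V$.
\end{cor}
\begin{proof}
The projection of $b$ to $U$ is a partner of $W$, hence a multiple of $b$, hence zero. So $J$ is orthogonal to $U$. The products of two elements of $J$ lie in the $U$-module generated by the coefficients of $Y(b,z)b$, which is contained in $U$.
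\end{proof}

\subsection{Modules of Small Weight}
We begin with the untwisted case.
\begin{prop}\label{prop:light}
Let $V$ be a unitary \voa{}.
\begin{enumerate}
\item If $a\in V$ is a Zamolodchikov vector, then every light primary vector of $V$ lies in $\C a$.
\item If $(W,b)$ is a triality pair in $V$, then every light primary vector of $V$ lies in $\C W+\C b$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E$ be $\R a$ or $\R W+\R b$. If the claim fails, let $h\leq4$ be the smallest positive weight for which the space $S$ of vectors in $\Pi_h$ orthogonal to $E$ is non-zero. Below weight $h$ the space $V$ is spanned by vectors in $\Vir$ and $E$, and the modes of $E$ map these to vectors orthogonal to $S$. Hence $S$ consists of ground states for $E$.

In case (1), \eqref{eq:comm} and \eqref{eq:vir} give $\|a_{-1}v\|^2=f_2=-\alpha(3,h)<0$ for a unit vector $v\in S$, which is absurd.

In case (2) the Hermitian operators $W_0$ and $b_0$ preserve $S$. The singular part of $Y(W,z)b$ consists of descendants of $b$ with real coefficients. So on $S$ the skew-Hermitian operator $[W_0,b_0]$ is a real multiple of $b_0$ and hence zero. Let $v\in S$ be a joint eigenvector of norm $1$ and define $w\in E$ by $d_0v=(d,w)v$ for $d\in E$. By \eqref{eq:square} there is a unit vector $a\in E$ with
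\begin{equation*}
t=(a^2,w)=-C\|w\|.
\end{equation*}
Then $f_2=-C\|w\|-\alpha(4,h)<0$ and $s_0=(a,w)^2\leq\|w\|^2$.

For $h=1,2$ this contradicts \eqref{eq:f23}, where all coefficients are positive.

For $h=3$ the equations \eqref{eq:h3} imply $f_2\geq-\frac{4}{7}\|w\|^2$ and $f_1+\frac{5}{2}f_2\geq0$. The first inequality gives $\|w\|>\frac{7}{4}C$. The second gives $C\|w\|<\frac{48}{5c}<C^2$, a contradiction.

For $h=4$ we use \autoref{prop:ineq}. It shows $\|w\|\leq C$ and $C\|w\|\leq(a,w)^2\leq\|w\|^2$. So $\|w\|$ is $0$ or $C$, and equality holds in the proposition. Hence $\|w\|=C$ and, after changing the sign of $a$ if necessary, $w=-Ca$. Then $a^2=Ca$, and $v$ is a partner of $a$. But $a$ forms a triality pair with a vector in $E$, and $v$ is orthogonal to $E$. This contradicts \autoref{prop:partner}.
\end{proof}

The twisted case is the only place where the full assumption $c\geq1000$ is needed.
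\begin{prop}\label{prop:twisted}
Let $(W,b)$ be a triality pair in a unitary \voa{} $V$ and $\sigma$ an involution of $V$ with $\sigma W=W$ and $\sigma b=-b$. Then no unitary, $\sigma$-twisted $V$-module has lowest weight $h\in\{\frac{1}{2},1,\frac{3}{2},\ldots,4\}$.
\end{prop}
\begin{proof}
Let $v$ be a unit vector of lowest weight $h$ with $W_0v=\lambda v$. We write $f_m$ and $f_m'$ for the coefficients \eqref{eq:tchannel} belonging to $a=W$ and $a=b$, and we abbreviate $\alpha=\alpha(4,h)>0$. The singular parts of $Y(W,z)W$ and $Y(b,z)b$ differ only in the sign of $W$ and its descendants. By \eqref{eq:fc}, \eqref{eq:t} and \autoref{lem:desc},
\begin{equation*}
f_1'=f_1=\frac{8h}{c},\qquad f_2=C\lambda-\alpha,\qquad f_2'=-C\lambda-\alpha,\qquad f_3'=f_3-2\vartheta C\lambda
\end{equation*}
where
\begin{equation*}
\vartheta=-\frac{2}{9}+\frac{e_4(4)e_4(h)}{N_4}=-\frac{2}{9}+\frac{28(3h+2)}{9(c+24)}\in\big(-\tfrac{2}{9},0\big).
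\end{equation*}
We note that $C^2<15/c$.

Suppose $h\leq\frac{3}{2}$. Then \eqref{eq:f23} gives $C\lambda-\alpha\geq9\lambda^2/h$, so that $\alpha\leq hC^2/36<h/(2c)$. But the definition of $\alpha$ shows $\alpha>7h/(10c)$.

Suppose $h\geq2$. Then \eqref{eq:f23} gives $f_3\geq2\lambda^2$. Now take $a=b$, whose modes are half-integral. Solving \eqref{eq:schannel} for $s_{5/2}$ we obtain
\begin{equation*}
s_{5/2}=P(\tfrac{5}{2})-k_1P(\tfrac{3}{2})+k_2P(\tfrac{1}{2}),\qquad k_1=\frac{121}{4(2h+3)},\quad k_2=\frac{9801}{64(h+1)(2h+3)}.
\end{equation*}
By \eqref{eq:comm} this equals $l_0+l_1f_1'+l_2f_2'+l_3f_3'$ with
\begin{align*}
l_0&=-\frac{33+9k_1+5k_2}{2048},&l_1&=\frac{63+7k_1+3k_2}{256},\\
l_2&=\frac{35-5k_1-k_2}{16},&l_3&=\frac{5-3k_1+k_2}{2}.
\end{align*}
The values, rounded to three decimal places, are:
\begin{equation*}
\begin{array}{c|rrrrr}
h&2&5/2&3&7/2&4\\\hline
l_0&-0.053&-0.046&-0.041&-0.038&-0.035\\
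l_1&0.450&0.414&0.388&0.369&0.354\\
l_2&0.381&0.664&0.871&1.029&1.154\\
l_3&-0.336&-0.437&-0.415&-0.336&-0.233
\end{array}
\end{equation*}
In each case $l_0<-\frac{1}{30}$, $8hl_1<12$, $0<l_2<\frac{6}{5}$ and $-\frac{1}{2}<l_3<-\frac{1}{5}$. Therefore
\begin{equation*}
s_{5/2}<-\frac{1}{30}+\frac{12}{c}+\frac{3}{2}C|\lambda|-\frac{2}{5}\lambda^2\leq-\frac{1}{30}+\frac{12}{c}+\frac{45}{32}C^2<-\frac{1}{30}+\frac{33.1}{c}<0.
\end{equation*}
This is impossible for a squared norm.
\end{proof}

\subsection{Subalgebras and Extensions}
The following definition includes the case that only one half of a triality pair lies in $V$.
\begin{defi}[Exceptional \VOA{}]
A \strat{}, unitary \voa{} $V$ is called \emph{exceptional} if one of the following holds:
\begin{enumerate}
\item[(a)] $V$ contains a Zamolodchikov vector,
\item[(b)] $V$ contains a triality pair,
\item[(c)] $V$ has a \strat{}, unitary subalgebra $U$ with a $\Z_2$-graded, unitary extension $U\oplus J$ that contains a triality pair $(W,b)$ with $W\in U$ and $b\in J$.
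\end{enumerate}
\end{defi}
It is clear that unitary extensions of exceptional \voa{}s are exceptional. The point is that the property also passes to subalgebras.

\begin{thm}[Descent]\label{thm:descent}
Let $V$ be exceptional of central charge $c\geq1000$. Then $\mu(V)\geq3$, and every \strat{}, unitary subalgebra $V'$ of $V$ with $\mu(V')\leq4$ is exceptional.
\end{thm}
\begin{proof}
In case (a) both statements are immediate from \autoref{prop:light}.

In case (b) the same proposition shows that $\mu(V)=4$ and that $\Pi_4^\R(V')$ is a non-zero subalgebra of $\R W+\R b$. By \eqref{eq:square} it contains a unit vector $a$ with $a^2=Ca$, and we may assume $a=W$. If $b\in V'$, then $V'$ satisfies (b). Otherwise it satisfies (c) by \autoref{cor:graded}.

It remains to consider the case that (c) holds and (b) does not. We apply \autoref{prop:current} and obtain $g$, the decomposition $V=V^+\oplus V^-$ and a $\Z_2$-graded, unitary \voa{} $V^+\oplus J'$ with $W\in V^+$ and $b\in J'$. By \autoref{prop:light} the light primary vectors of $V^+$ are multiples of $W$. By \autoref{prop:twisted}, applied to $U\oplus J$, there are none in $V^-$. Hence $\mu(V)=4$ and $W\in V'$.

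Next we show that there is no non-zero homomorphism $\phi\colon V^+\to V^-$ of $\langle W\rangle$-modules. Otherwise we can rescale $\phi$ and find a homogeneous unit vector $v\in V^+$ with $\phi^*\phi v=v$. Then $(\phi v,o(q)\phi v)=(v,o(q)v)$ for all $q\in\langle W\rangle$. Consider the functions $\Phi$ belonging to $a=b$ and the two vectors $v$ and $\phi v$. By \autoref{prop:partner} all the $q_j$ lie in $\langle W\rangle$, so that the two functions have the same expansion \eqref{eq:tchannel} at $z=1$. But $v$ lies in an untwisted and $\phi v$ in a twisted module for $U\oplus J$. So the first function is rational and the second is $z^{1/2}$ times a rational function. This is impossible as they are non-zero.

The orthogonal projection onto $V'$ is a self-adjoint endomorphism of the $\langle W\rangle$-module $V$. By what we have just shown it preserves $V^+$ and $V^-$. Hence $V'$ is stable under $g$, and $U':=V'\cap V^+=(V')^g$ is a \strat{}, unitary subalgebra of $V'$. It contains $W$ but not $b$. Applying \autoref{cor:graded} to $U'$ inside $V^+\oplus J'$ we see that $V'$ satisfies (c).
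\end{proof}


\section{Iterated Orbifolds}\label{sec:main}
We now combine the results of the last two sections.

\begin{thm}[Minimal Weight of Iterated Orbifolds]\label{thm:main}
Let $V^{(0)}$ be a \strat{}, unitary \voa{} of central charge $c\geq1000$ with $\mu(V^{(0)})\leq2$. Let $V^{(1)},\ldots,V^{(m)}$ be \voa{}s such that each $V^{(i+1)}$ is an extension of $(V^{(i)})^{G_i}$ for a finite subgroup $G_i$ of $\Aut(V^{(i)})$. Then
\begin{equation*}
\mu(V^{(m)})\leq4.
\end{equation*}
\end{thm}
\begin{proof}
By \autoref{prop:known} we may assume, conjugating the groups one after the other, that all $V^{(i)}$ are \strat{} and unitary, that $G_i$ consists of unitary automorphisms and that $U^{(i)}:=(V^{(i)})^{G_i}$ is a \strat{}, unitary subalgebra of both $V^{(i)}$ and $V^{(i+1)}$.

We show by induction that $\mu(V^{(i)})\leq4$ and that $V^{(i)}$ is not exceptional. For $i=0$ this follows from the first statement of \autoref{thm:descent}. Suppose it holds for some $i<m$. Then $\mu(U^{(i)})\leq4$ by \autoref{thm:inv}, and hence $\mu(V^{(i+1)})\leq4$. If $V^{(i+1)}$ were exceptional, then so would be $U^{(i)}$ by \autoref{thm:descent}, and therefore also its extension $V^{(i)}$. This completes the induction.
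\end{proof}
The proof uses only that $V^{(0)}$ has a light primary vector and is not exceptional. Some lower bound on $c$ is necessary, as the fixed-point subalgebra of $V^\natural$ under the Monster shows.

By an \emph{orbifold construction} of a holomorphic \voa{} $V$ we mean any holomorphic extension of $V^G$ for a finite group $G$. This includes the cyclic orbifold construction of \cite{EMS20}, its inverse and all non-abelian orbifolds with any choice of discrete torsion.

\begin{cor}\label{cor:main}
Let $V$ be a holomorphic \voa{} of central charge $c>0$ obtained from the \voa{}s of positive-definite, even, unimodular lattices by finitely many orbifold constructions and tensor products. Then $\mu(V)\leq4$ if $c\geq1000$, and $\mu(V)\leq42$ in any case. In particular, $V$ is not extremal if $c\geq1000$.
\end{cor}
\begin{proof}
All \voa{}s that occur are \strat{} and unitary by \autoref{prop:known}. Moreover, $V$ is obtained by orbifold constructions alone from some $V^{(0)}$ that is either a lattice \voa{} or a tensor product of two factors with conformal vectors $\omega',\omega''$ of central charges $c',c''>0$. In the first case $\mu(V^{(0)})=1$, and in the second $c''\omega'-c'\omega''$ is primary of weight $2$. So \autoref{thm:main} applies if $c\geq1000$. For $c<1000$ Höhn's bound gives $\mu(V)\leq\lfloor c/24\rfloor+1\leq42$.
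\end{proof}


\end{document}
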